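\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{lettercorollary}[lettertheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\TT}{\mathbf{T}}
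\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Qsol}{\mathbf{Q}^{\mathrm{sol}}}

\begin{document}

\title{Universality for $p$-adic $L$-functions of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which analytic functions are limits, up to scalars, of the $p$-adic
$L$-functions of the twists of a fixed elliptic curve by characters of order $p$.
Under standard hypotheses at an ordinary prime $p$, they are exactly the
functions that satisfy the functional equation. As a consequence, the zeros of
these $p$-adic $L$-functions are dense in their disc of convergence.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

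\section{Introduction}

\subsection{Overview}

Voronin's universality theorem \cite{Vo} says that every zero-free holomorphic
function on a small disc, in the right half of the critical strip, can be
approximated by vertical shifts of $\zeta(s)$. Bagchi \cite{Ba} proved a version
in which the shifts are replaced by twists by Dirichlet characters. Much less is
known about the values and zeros of $p$-adic $L$-functions in families; the
distribution of their zeros is posed as an open problem in \cite{AIM}.

In this paper we solve the universality problem for the twists of an elliptic
curve $E/\QQ$ by characters $\chi$ of order $p$. The answer differs in shape
from the complex one. The function $L_p(E,\chi,s)$ lives on a disc centred at
$s=1$, and $\chi^{-1}$ is conjugate to $\chi$ over $\Qp$. The functional equation
therefore relates this function to its own conjugate, and the same relation must
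hold for any limit of such functions. We show that this is the only obstruction.

\subsection{Statements of the main results}

Let $E/\QQ$ be an elliptic curve of conductor $N$ and root number $w$, and let
$p\ge5$ be a prime. The following is assumed throughout.

\begin{hypothesis}\label{hyp}\mbox{}
\begin{itemize}
\item[(H1)] $E$ has good ordinary reduction at $p$, and $a_p\not\equiv1\bmod p$.
\item[(H2)] The representation $G_\QQ\to\GL_2(\Fp)$ on $E[p]$ is surjective.
\item[(H3)] $E(\QQ_v)[p]=0$ for every prime $v\mid N$.
\item[(H4)] The $p$-adic $L$-function of $E$ has $\mu$-invariant zero.
\end{itemize}
\end{hypothesis}

If $E$ has no complex multiplication, then (H1)--(H3) hold for a set of primes of
density one \cite{Se2,Se3}. If also $L(E,1)\ne0$, then (H4) holds for all but
finitely many of these primes, because the $p$-adic $L$-function is a unit.
Greenberg's conjecture \cite[Conjecture 1.11]{Gr} predicts that (H4) follows from
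(H1) and (H2).

Let $\zeta$ be a primitive $p$-th root of unity, and put
\[ K=\Qp(\zeta),\qquad \cO=\Zp[\zeta],\qquad \varpi=\zeta-\zeta^{-1},\qquad
   \Lambda=\cO[[T]]. \]
We give $\Lambda$ its $(\varpi,T)$-adic topology. Let $a\mapsto\bar a$ be the
automorphism of $K$ inverting $\zeta$, and extend it to a continuous involution
$\dagger$ of $\Lambda$ by $(1+T)^\dagger=(1+T)^{-1}$.

Fix any finite set $V$ of primes containing those dividing $Np$. Let $\cX$ be the
set of primitive Dirichlet characters $\chi$ of order $p$, with values in $\cO$,
such that $\chi(v)=1$ for all $v\in V$. Each $\chi\in\cX$ has a $p$-adic
$L$-function
\[ L_p(E,\chi,s)=\cL_\chi\big((1+p)^{s-1}-1\big),\qquad \cL_\chi\in\Lambda. \]
We include the factor $\langle N\rangle^{(s-1)/2}$ in its definition (see
\S\ref{sect:Lp}), so that the functional equation reads
$\cL_\chi^\dagger=w\cL_\chi$.

For $0<\rho<p^{(p-2)/(p-1)}$, let $\cA_\rho$ be the Banach algebra of power
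series in $s-1$ over $K$ which converge on $|s-1|\le\rho$. It carries the
involution $F^\dagger(s)=\bar F(2-s)$, where $\bar F$ is obtained by conjugating
the coefficients.

\begin{lettertheorem}\label{thmA}
A function $F\in\cA_\rho$ lies in the closure of the set
\[ \{\,c\cdot L_p(E,\chi,s) : c\in K^\times,\ \chi\in\cX\,\} \]
if and only if $F^\dagger=\varepsilon F$ for some $\varepsilon\in K^\times$.
\end{lettertheorem}

The scalars are needed because the $\cL_\chi$ are integral. We deduce Theorem
\ref{thmA} from a more precise statement without scalars. Let
$d=\dim_{\Fp}\Sel_p(E/\QQ)$.

\begin{lettertheorem}\label{thmB}
Every $F\in\varpi^{d+4}\Lambda$ with $F^\dagger=wF$ lies in the closure of
$\{\cL_\chi:\chi\in\cX\}$ in $\Lambda$.
\end{lettertheorem}

Since $V$ is arbitrary, each approximation is achieved by infinitely many $\chi$.

\begin{lettercorollary}\label{corC}\mbox{}
\begin{itemize}
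\item[(i)] The zeros of the series $\cL_\chi$, for $\chi\in\cX$, are dense in the
open unit disc of $\mathbf{C}_p$.
\item[(ii)] For every $k\ge1$ and $\delta>0$ there is a $\chi\in\cX$ such that
$L(E,\chi,1)\ne0$, while $L_p(E,\chi,s)$ has at least $k$ zeros, counted with
multiplicity, in $|s-1|<\delta$.
\item[(iii)] Every $a\in\varpi^{d+4}\cO$ with $\bar a=wa$ is a $p$-adic limit of
algebraic central values $G(\chi)L(E,\chi^{-1},1)/\Omega_E$ with $\chi\in\cX$.
Here $G(\chi)$ is the Gauss sum and $\Omega_E$ the real N\'eron period.
\end{itemize}
\end{lettercorollary}

\begin{remark}
The functional equation singles out a $p$-adic ``critical line''
$\{s\in K:s+\bar s=2\}$. Part (i) shows that the zeros are confined neither to
this line nor to any other proper closed subset of the disc. Our results are
existence statements: we do not show that the approximating characters have
positive density.
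\end{remark}

\subsection{Outline of the proof}

We work with characters of the form
\[ \chi_x=\prod_{\ell\in P}\chi_\ell\cdot\prod_{q\in Q}\chi_q^{x_q},
   \qquad x\in\{\pm1\}^Q, \]
where $\chi_\ell$ and $\chi_q$ have prime conductor, $Q$ is large, and $P$ has
$d+3$ elements. The series $\cL_{\chi_x}$ are interpolated by a single element
$\Theta$ of a ring with one variable for each $q\in Q$.

In \S\ref{sect:selmer} we use Kato's divisibility to identify $\Theta$, up to a
unit, with the determinant of a Selmer complex. After truncating in $T$, this
determinant is divisible by $\varpi^{d+3}$. Modulo $\varpi$, the quotient is a
determinant of values of cohomology classes at Frobenius elements.

In \S\ref{sect:leading} we choose $P$ \emph{after} $Q$, so that this leading term
is a unit times any prescribed anti-invariant element. The relevant matrix is
skew-Hermitian. The Chebotarev theorem controls its off-diagonal entries but not
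its diagonal, so we prepare in advance for every possible value of the last
diagonal entry.

This controls only one $\varpi$-adic digit of $\Theta$, but it does so in all the
variables at once. A monomial of degree $j$ in these variables first affects the
values of $\Theta$ a further $j$ digits along. In \S\ref{sect:cube} we use this
to find a leading term which forces the later digits to take every value allowed
by the functional equation, whatever the uncontrolled terms may be.

\subsubsection*{Comparison with earlier work}

Universality is known for Dirichlet $L$-functions over function fields
\cite{AGL}; we know of no such theorem in the literature for $p$-adic
$L$-functions of elliptic curves. Conjectural random matrix models for the zeros
of Kubota--Leopoldt $L$-functions are developed in \cite{EJV,DK,KSV}.

The closest results for our family of twists are those of
Fearnley--Kisilevsky--Kuwata \cite{FKK} and Kriz--Nordentoft \cite{KN}. The
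latter authors interpolate the twisted central values by a measure, and show that
the minimal valuation is often attained. These results concern non-vanishing and
valuations, whereas we prescribe arbitrarily many digits of arbitrarily many
Taylor coefficients.

Several ideas in the proof come from elsewhere. Our leading term is an
equivariant form of Kurihara's derived modular symbols \cite{Ku}. Transverse
local conditions and skew-Hermitian descriptions of Selmer groups are due to
Mazur and Rubin \cite{MR1,MR2}. The diagonal entries of our matrix resemble the
spins of \cite{FIMR}, and our way round them is a variant of the doubling
argument of Khare--Larsen--Ramakrishna \cite{KLR}. The use of higher differences
over a product set of twists is related to Smith's method \cite{Sm}. The
comparison of $\lambda$-invariants follows Greenberg and Vatsal \cite{GV}.

\section{Setup and notation}

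For a $\Zp$-module $M$ with an involution $\dagger$, we write $M^\pm$ for the two
eigenspaces. Dirichlet characters are viewed as Galois characters by sending an
arithmetic Frobenius at $\ell$ to $\ell$.

\subsection{$p$-adic $L$-functions}\label{sect:Lp}

Let $\kappa:\Zp^\times\to\Zp[[T]]^\times$ be the character
$a\mapsto(1+T)^{\log_p(a)/\log_p(1+p)}$. For $f$ prime to $Np$, let $\mu_f$ be
the measure on $\Zp^\times\times(\ZZ/f\ZZ)^\times$ attached in \cite{MTT} to the
plus modular symbols of $E$, normalised by $\Omega_E$, and to the unit root
$\alpha$ of $X^2-a_pX+p$. It is $\Zp$-valued, since $E[p]$ is irreducible and
$p\nmid2N$ (see \cite[\S3]{GV}).

Let $\Xi$ be a continuous character of this group with values in the principal
units of a complete Noetherian local ring with residue field $\Fp$. We set
\[ \cL_f(\Xi)=\Xi(N)^{1/2}\int\Xi\,\mathrm{d}\mu_f. \]
The functional equation \cite[\S I.17]{MTT} and the Hecke relation for modular
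symbols give
\begin{align}
\cL_f(\Xi^{-1})&=w\,\cL_f(\Xi),\label{eq:fe}\\
\cL_{f\ell}(\Xi)&=\big(a_\ell-\Xi(\ell)-\Xi(\ell)^{-1}\big)\cL_f(\Xi)
\qquad\text{for primes }\ell\nmid fNp.\label{eq:norm}
\end{align}
We put $\cL_E=\cL_1(\kappa)$, and $\cL_\chi=\cL_f(\chi\kappa)$ for $\chi\in\cX$
of conductor $f$. Since $\chi(p)=\chi(N)=1$, we have
\begin{equation}\label{eq:interp}
\cL_\chi(0)=(1-\alpha^{-1})^2\,G(\chi)L(E,\chi^{-1},1)/\Omega_E,
\end{equation}
and $1-\alpha^{-1}\in\Zp^\times$ by (H1).

\subsection{Results from Iwasawa theory}

For a number field $L$, let $L_\infty$ be its cyclotomic $\Zp$-extension and
$X(L)$ the Pontryagin dual of $\Sel_{p^\infty}(E/L_\infty)$. The local condition
above $p$ is the one defined by the ordinary filtration
\cite[Proposition 2.4]{Gr}. Let $\gamma\in\Gal(\QQ_\infty/\QQ)$ satisfy
$\kappa(\gamma)=1+T$.

\begin{theorem}\label{thm:inputs}\mbox{}
\begin{itemize}
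\item[(a)] \textup{(Kato.)} Let $\chi\in\cX$ cut out the field $L$. Then
$X(L)\otimes K$ is finite-dimensional, and the characteristic polynomial of
$\gamma-1$ on its $\chi$-eigenspace divides $\cL_\chi$ in $\Lambda[1/p]$.
\item[(b)] \textup{(Kato, Skinner--Urban, Burungale--Castella--Skinner.)} The
characteristic ideal of $X(\QQ)$ is generated by $\cL_E$.
\item[(c)] \textup{(Greenberg--Vatsal.)} Dropping the local conditions above
finitely many primes $v\ne p$ multiplies the characteristic ideal of $X(\QQ)$ by
those of the duals of $\bigoplus_{v'\mid v}H^1(\QQ_{\infty,v'},E[p^\infty])$. For
$v\nmid N$, this factor is generated by $1-a_vv^{-1}\kappa(v)+v^{-1}\kappa(v)^2$.
\end{itemize}
\end{theorem}

Part (a) is \cite[Theorem 17.4]{Ka}, applied to the twisted newform. For (b)
under (H1) and (H2), see \cite{BCS}, which builds on \cite{Ka,SU}. Part (c) is
\cite[Corollary 2.3, Proposition 2.4]{GV}. Changing the convention for the Galois
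action on a dual inverts $\chi$ and $\gamma$ together, so by \eqref{eq:fe} it
does not affect (a) or (b).

\subsection{Coefficient rings}\label{sect:rings}

For a finite set $Q$ and an integer $m\ge1$, define
\[ \cB=\cO[Z_q:q\in Q]/(Z_q^2-\varpi^2),\qquad \cR=\cB[[T]],\qquad
   R=\cR/(\varpi,T^m)=\Fp[T,Z_q]/(T^m,Z_q^2). \]
These are complete local rings with residue field $\Fp$. The finite ring $R$ is a
complete intersection, hence self-injective. We extend $\dagger$ to these rings
by $Z_q^\dagger=-Z_q$.

Each $x\in\{\pm1\}^Q$ gives an evaluation map $\cR\to\Lambda$,
$Z_q\mapsto x_q\varpi$, which we write as $H\mapsto H(x)$. These maps commute
with $\dagger$ and are jointly injective. The element
$g_q=\frac12(\zeta+\zeta^{-1}+Z_q)$ satisfies $g_q(x)=\zeta^{x_q}$. Hence
$g_q^p=1$ and $g_q^\dagger=g_q^{-1}$.

\subsection{Auxiliary primes}\label{sect:primes}

Fix a basis $e_1,e_2$ of $T_pE$, and let $\beta$ be the coordinate function of
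$e_2$. As $p\ge5$, (H2) implies that $G_\QQ$ surjects onto $\GL_2(\Zp)$, and
$\SL_2(\Zp)$ is topologically perfect \cite[IV.3.4]{Se1}. So if $\Qsol$ is the
maximal solvable extension of $\QQ$, the image of $G_{\Qsol}$ is $\SL_2(\Zp)$.
Choose $\sigma_0,\sigma_1\in G_{\Qsol}$ such that $\sigma_0$ acts on $T_pE$ as
$-1$, and
\[ \sigma_1e_1=e_1,\qquad \sigma_1e_2=e_1+e_2. \]

In \S\S\ref{sect:selmer}--\ref{sect:leading}, $Q$ is a finite set of primes
$q\notin V$ whose Frobenius on $\QQ(E[p],v^{1/p}:v\in V)$ is $\sigma_0$. There
are infinitely many such primes. They satisfy $q\equiv1\bmod p$ and
$E(\QQ_q)[p]=0$. For each of them we fix a character
$\chi_q=\zeta^{\nu_q}\in\cX$ of conductor $q$, where $\nu_q:G_\QQ\to\ZZ/p\ZZ$.

Choose $n$ so large that
\begin{equation}\label{eq:J}
J:=\big(p^n,\ (1+T)^{p^{n-1}}-1\big)\cR\ \subseteq\ (\varpi^{d+4},T^m)\cR.
\end{equation}

\begin{definition}
An \emph{auxiliary prime} is a prime $\ell\notin V\cup Q$, together with a place
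of $\overline\QQ$ above it whose Frobenius agrees with $\sigma_1$ on
$\QQ(E[p^n],v^{1/p},\mu_q:v\in V,\ q\in Q)$. Two distinct auxiliary primes are
\emph{unlinked} if each is a $p$-th power modulo the other. An \emph{admissible
set} is a finite set of pairwise unlinked auxiliary primes.
\end{definition}

An auxiliary prime satisfies $\ell\equiv1\bmod p^n$. We fix $\chi_\ell\in\cX$ of
conductor $\ell$. At the chosen place we fix an inertia element $\tau_\ell$ with
$\chi_\ell(\tau_\ell)=\zeta$, and a Frobenius element $\varphi_\ell$ with
$\chi_\ell(\varphi_\ell)=1$.

For an admissible set $P$, put
\[ \Xi=\kappa\cdot\prod_{q\in Q}g_q^{\nu_q}\cdot\prod_{\ell\in P}\chi_\ell:
   G_\QQ\to\cR^\times,\qquad \Theta=\cL_f(\Xi)\in\cR, \]
where $f$ is the product of the primes in $P\cup Q$. Evaluation at $x$ sends
$\Xi$ to $\chi_x\kappa$, and $\chi_x\in\cX$ has conductor exactly $f$. Since
$\Xi^\dagger=\Xi^{-1}$, we obtain
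\begin{equation}\label{eq:theta}
\Theta(x)=\cL_{\chi_x},\qquad \Theta^\dagger=w\Theta.
\end{equation}
For $\ell\in P$ we have $\Xi(\tau_\ell)=\zeta$ and
$\Xi(\varphi_\ell)=\kappa(\ell)\equiv1\bmod J$.

Let $\TT=T_pE\otimes\cR(\Xi)$. For $A=R$ or $\Fp$, the module
$M_A=\TT\otimes_{\cR}A$ is independent of $P$.

\section{Selmer complexes}\label{sect:selmer}

\subsection{A square presentation}

Let $P$ be admissible. Let $S$ consist of $\infty$, the primes dividing $Np$, and
$P\cup Q$. The ordinary filtration gives an exact sequence
$0\to\TT^+\to\TT\to\TT/\TT^+\to0$ of $G_{\Qp}$-modules; here, and in $M_A^+$, the
superscript refers to this filtration.

Two local vanishing statements follow from local duality, the local Euler
characteristic formula and d\'evissage. They hold for $\TT$ and for its tensor
product with any finite $\cR$-module.
\begin{itemize}
\item At $v\mid N$ and at $v\in Q$, the local cohomology vanishes in all degrees,
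because $E(\QQ_v)[p]=0$.
\item At $p$, the cohomology of $\TT^+$ and of $\TT/\TT^+$ is concentrated in
degree $1$, by (H1).
\end{itemize}

Following \cite{Ne}, let $C_P$ be the mapping fibre of
$R\Gamma(G_{\QQ,S},\TT)\to R\Gamma(\Qp,\TT/\TT^+)$. This is a perfect complex,
and its formation commutes with derived base change
\cite[Proposition 1.6.5]{FK}. For $A=R$ or $\Fp$ we put
\[ \Sel^P(A)=H^1(C_P\otimes^{\mathbf L}A)
   =\ker\big(H^1(G_{\QQ,S},M_A)\to H^1(\Qp,M_A/M_A^+)\big). \]
Thus no condition is imposed at the primes in $P$. By (H1), the Kummer image of
$E(\Qp)$ is the line $H^1(\Qp,M_{\Fp}^+)$, so
$\Sel^\varnothing(\Fp)=\Sel_p(E/\QQ)$.

\begin{proposition}\label{prop:square}
The complex $C_P$ is represented by $\cR^r\xrightarrow{D}\cR^r$ in degrees $1$
and $2$, where $r=\dim\Sel^P(\Fp)$. The localisation map
\[ H^2(C_P\otimes^{\mathbf L}\Fp)\to\bigoplus_{\ell\in P}H^2(\QQ_\ell,E[p]) \]
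is surjective, and $r\ge\#P$.
\end{proposition}

\begin{proof}
The cohomology of $C_P\otimes^{\mathbf L}\Fp$ lies in degrees $1$ and $2$. The
global Euler characteristic formula gives
$\dim H^1(G_{\QQ,S},E[p])-\dim H^2(G_{\QQ,S},E[p])=1$, and the local term at $p$
has dimension $1$. So both cohomology groups have dimension $r$, and a minimal
free model has the stated form.

The group $H^2(C_P\otimes^{\mathbf L}\Fp)$ surjects onto $H^2(G_{\QQ,S},E[p])$.
This in turn surjects onto the sum of the local groups, by Poitou--Tate duality,
since $E(\QQ)[p]=0$. Each local group has dimension $1$.
\end{proof}

\subsection{Relation to the $p$-adic $L$-function}

\begin{proposition}\label{prop:mc}
We have $\Theta\in\cR^\times\cdot\det D$.
\end{proposition}

\begin{proof}
Fix $x$, and let $X_x$ be the cokernel of the transpose of $D(x)$. Its Pontryagin
dual is the kernel of $D(x)$ on $(\Lambda^\vee)^r$. By Shapiro's lemma, this
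kernel is the Selmer group of $E[p^\infty]\otimes\cO(\chi_x)$ over $\QQ_\infty$,
with the conditions at the primes of $S$ other than $p$ dropped. The local
cohomology groups at these primes are zero, except above $P$. There they are
killed by $\zeta-1$, as inertia acts through $\chi_\ell$. Hence $X_x[1/p]$ is the
eigenspace of Theorem \ref{thm:inputs}(a), and
\begin{equation}\label{eq:div}
\det D(x)\ \text{ divides }\ \Theta(x)\ \text{ in }\ \Lambda[1/p].
\end{equation}

Now reduce modulo the maximal ideal of $\cB$, so that $\Xi$ becomes $\kappa$. By
\eqref{eq:norm}, the image of $\Theta$ in $\Fp[[T]]$ is that of
\[ \cL_E\cdot\prod_{\ell\in P\cup Q}
   \big(a_\ell-\kappa(\ell)-\kappa(\ell)^{-1}\big), \]
which is non-zero by (H4). The reduction of $C_P$ is also the reduction of the
analogous complex for $T_pE\otimes\Zp[[T]](\kappa)$, with the same set $S$. By
the argument above, the determinant of the latter complex generates the
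characteristic ideal computed by Theorem \ref{thm:inputs}(b) and (c). The primes
dividing $N$ contribute nothing, and the primes of $P\cup Q$ are $1$ modulo $p$.
So the images of $\det D$ and $\Theta$ in $\Fp[[T]]$ agree up to a unit.

By Weierstrass preparation over $\cB$, the elements $\det D$ and $\Theta$ are
therefore unit multiples of distinguished polynomials $W_1,W_2\in\cB[T]$ of the
same degree. By \eqref{eq:div} we have $W_1(x)=W_2(x)$ for every $x$. Hence
$W_1=W_2$.
\end{proof}

\subsection{Local computations}

Let $\ell\in P$. The group $G_{\QQ_\ell}$ acts on $\TT$ through its maximal
pro-$p$ quotient. The kernel of this quotient has order prime to $p$. The
quotient has cohomological dimension $2$ and is generated by $\tau=\tau_\ell$ and
$\varphi=\varphi_\ell$, with the single relation $\varphi\tau=\tau^\ell\varphi$.
On $\TT$ we have $\tau^\ell=\zeta$ and $1+\tau+\dots+\tau^{\ell-1}=1$. So the
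resolution attached to this presentation represents $R\Gamma(\QQ_\ell,\TT)$ by
\begin{equation}\label{eq:local}
\TT\xrightarrow{\ a\mapsto((\zeta-1)a,\ (\varphi-1)a)\ }\TT\oplus\TT
\xrightarrow{\ (a,b)\mapsto(\varphi-1)a-(\zeta-1)b\ }\TT,
\end{equation}
compatibly with base change. A cocycle $c$ corresponds to the pair
$(c(\tau),c(\varphi))$.

Let $A=R$ or $\Fp$. On $M_A$, the element $\tau$ acts trivially and $\varphi$
acts as $\sigma_1$. Hence $H^1(\QQ_\ell,M_A)=H^1(\QQ_\ell,E[p])\otimes A$ is free
of rank $2$, with coordinates $y_\ell,t_\ell$ given by
\[ y_\ell(c)=\beta(c(\varphi)),\qquad c(\tau)=t_\ell(c)\,e_1. \]
The unramified classes are those with $t_\ell=0$.

The Weil pairing on $E[p]$ and the form $(a,a')\mapsto aa'^\dagger$ on $A$ give a
Galois-equivariant pairing $M_A\times M_A\to A\otimes\mu_p$. Consider the
resulting cup product at $\ell$. On $H^1(\QQ_\ell,E[p])$ it is perfect and
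symmetric. The line $t_\ell=0$ is isotropic. So is the line $y_\ell=0$, whose
classes come from the isotropic submodule $\Fp e_1$. After rescaling $t_\ell$ by
an element of $\Fp^\times$, the cup product over $A$ is therefore
$y_\ell(c)t_\ell(c')^\dagger+t_\ell(c)y_\ell(c')^\dagger$.

The local conditions outside $P$ are isotropic, so global reciprocity gives
\begin{equation}\label{eq:recip}
\sum_{\ell\in P}\big(y_\ell(c)\,t_\ell(c')^\dagger+t_\ell(c)\,y_\ell(c')^\dagger\big)=0
\qquad\text{for all }c,c'\in\Sel^P(A).
\end{equation}

\begin{proposition}\label{prop:leading}
Suppose that $r=\#P$. For $A=R$ or $\Fp$, the module $\Sel^P(A)$ is free of rank
$r$. There is an $r\times r$ matrix $Y$ over $\cR$ whose image over $A$
represents the map
\[ y_P=(y_\ell)_{\ell\in P}:\Sel^P(A)\to A^P, \]
and there is a unit $U\in\cR^\times$ with
$\det D\equiv U\varpi^r\det Y\bmod J$.
\end{proposition}

\begin{proof}
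Represent localisation by a chain map from $[\cR^r\to\cR^r]$ to the sum of the
complexes \eqref{eq:local}. Write $(a_\ell',b_\ell')$ for its components in
degree $1$, and $c_\ell'$ for those in degree $2$. Put
$Y=(\beta b'_\ell)_{\ell\in P}$ and $B=(\beta c'_\ell)_{\ell\in P}$.

The functional $\beta$ identifies $H^2(\QQ_\ell,E[p])=E[p]/(\varphi_\ell-1)$ with
$\Fp$. So $B$ is invertible, by Proposition \ref{prop:square} and Nakayama's
lemma. On $\TT$ we have $\beta\circ(\varphi_\ell-1)\equiv0\bmod J$, and hence
\[ BD\equiv-(\zeta-1)Y\pmod J. \]
This gives the congruence for $\det D$. By \eqref{eq:J} it also shows that $D$
vanishes over $A$. Thus $\Sel^P(A)=A^r$, and $Y$ induces $y_P$ by construction.
\end{proof}

\section{Prescribing the leading term}\label{sect:leading}

\subsection{An application of the Chebotarev theorem}

\begin{lemma}\label{lem:cheb}
Let $A=R$ or $\Fp$. Let $\cC\subset H^1(\QQ,M_A)$ be a finite $A$-submodule, and
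let $\psi\in\Hom_A(\cC,A)$. There are infinitely many auxiliary primes $\ell$,
unlinked with any given finite set of auxiliary primes, such that every $c\in\cC$
is unramified at $\ell$ and satisfies $y_\ell(c)=\psi(c)$.
\end{lemma}

\begin{proof}
Let $\Omega=\Qsol(E[p^\infty])$. The image of $\sigma_0$ in $\Gal(\Omega/\QQ)$ is
central and acts on $M_A$ as $-1$. Hence $H^1(\Omega/\QQ,M_A)=0$, and restriction
embeds $\cC$ in $\Hom(G_\Omega,M_A)$.

We claim that the evaluation map
\[ G_\Omega\to\Hom_A(\cC,M_A)=\Hom_A(\cC,A)\otimes_AM_A \]
is surjective. Its image is a $G_\QQ$-stable subgroup. The ring generated by the
action of $G_\QQ$ is all of $\End_A(M_A)$, since $G_{\Qsol}$ gives
$\End_{\Fp}(E[p])$ and the values of $\Xi$ generate $A$. So the image is
$I\otimes_AM_A$ for some submodule $I\subseteq\Hom_A(\cC,A)$. No non-zero element
of $\cC$ is killed by all of $I$. As $A$ is self-injective, this forces
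$I=\Hom_A(\cC,A)$, proving the claim.

Since $\beta\circ(\sigma_1-1)=0$, the map $c\mapsto\beta(c(\sigma_1))$ is well
defined on $\cC$. By the claim there is a $g\in G_\Omega$ with
\[ \beta(c(g\sigma_1))=\beta(c(g))+\beta(c(\sigma_1))=\psi(c)
   \qquad\text{for all }c\in\cC. \]
Take a place whose Frobenius is $g\sigma_1$ on a sufficiently large finite Galois
extension of $\QQ$. It defines an auxiliary prime $\ell$ with $y_\ell=\psi$ on
$\cC$. For each given auxiliary prime $\ell'$, the element $g\sigma_1$ fixes the
solvable extension $\QQ(\mu_{p\ell'},\ell'^{1/p})$, so $\ell$ and $\ell'$ are
unlinked.
\end{proof}

\subsection{Construction of the set $P$}

\begin{lemma}\label{lem:P0}
There is an admissible set $P_0$ with $d$ elements such that $y_{P_0}$ is
injective on $\Sel^{P_0}(\Fp)$. For every admissible $P\supseteq P_0$ we have
$r=\#P$.
\end{lemma}

\begin{proof}
Write $N_P$ for the kernel of $y_P$ on $\Sel^P(\Fp)$, so that
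$\dim N_\varnothing=d$. Suppose $0\ne c\in N_P$. By Lemma \ref{lem:cheb}, choose
$\ell$ unlinked with $P$ such that $y_\ell(c)\ne0$. If $c'\in N_{P\cup\{\ell\}}$,
then \eqref{eq:recip} gives $y_\ell(c)t_\ell(c')=0$, so $c'$ is unramified at
$\ell$. Thus $N_{P\cup\{\ell\}}$ is the hyperplane $y_\ell=0$ in $N_P$. After $d$
steps we reach $P_0$.

For $P\supseteq P_0$, the functionals $y_\ell$ ($\ell\in P_0$) and $t_\ell$
($\ell\in P\setminus P_0$) have no common non-zero solution in $\Sel^P(\Fp)$. So
$r\le\#P$, and Proposition \ref{prop:square} gives equality.
\end{proof}

\begin{theorem}\label{thm:prescribe}
For every $h\in R^-$ there is an admissible set $P$, with $r=\#P=d+3$, such that
the determinant of $y_P:\Sel^P(R)\to R^P$ is a unit multiple of $h$.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:leading} and Lemma \ref{lem:P0}, the map $y_{P_0}$ is an
isomorphism over $R$. Let $\ell$ be an auxiliary prime unlinked with $P_0$. The
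map
\[ (y_{P_0},t_\ell):\Sel^{P_0\cup\{\ell\}}(R)\to R^{P_0}\oplus R \]
is injective, and its source and target have the same order. So there is a unique
class $c_\ell$ in its source with $y_{P_0}(c_\ell)=0$ and $t_\ell(c_\ell)=1$.
Classes $c_\ell$ for distinct $\ell$ are linearly independent over $R$, as one
sees by applying the $t_\ell$. Put $s_\ell=y_\ell(c_\ell)$. By \eqref{eq:recip},
\begin{equation}\label{eq:skew}
s_\ell\in R^-,\qquad y_\ell(c_{\ell'})=-y_{\ell'}(c_\ell)^\dagger
\quad\text{for unlinked }\ell,\ell'.
\end{equation}

Every $b\in R^-$ lies in the maximal ideal, because $\dagger$ acts trivially on
the residue field. So we may define $u(b)=b/2+(1+b^2/4)^{1/2}$, taking the square
root which is a principal unit. Then
\[ u(b)\,u(b)^\dagger=1,\qquad u(b)-u(b)^\dagger=b. \]

We now make three choices, using Lemma \ref{lem:cheb}. Each new prime is taken to
be unlinked with $P_0$ and with all primes chosen before it.
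\begin{enumerate}
\item For each $z$ in the finite set $R^-$, choose an auxiliary prime $\ell(z)$.
\item Choose $\ell_2$ with $y_{\ell_2}(c_{\ell(z)})=1$ for all $z\in R^-$.
\item Choose $\ell_3$ with $y_{\ell_3}(c_{\ell_2})=1$ and, for all $z\in R^-$,
\[ y_{\ell_3}(c_{\ell(z)})
   =u\big(h-s_{\ell(z)}s_{\ell_2}z-s_{\ell(z)}-s_{\ell_2}-z\big). \]
\end{enumerate}
We have no control over $s_{\ell_3}$, but it is one of the elements $z$. Put
$\ell_1=\ell(s_{\ell_3})$ and $P=P_0\cup\{\ell_1,\ell_2,\ell_3\}$. Write
$s_i=s_{\ell_i}$ and $u=y_{\ell_3}(c_{\ell_1})$.

We have $\Sel^P(R)=\Sel^{P_0}(R)\oplus\bigoplus_iRc_{\ell_i}$, and $y_P$ is block
triangular for this decomposition. The first diagonal block is invertible. By
\eqref{eq:skew}, the second has determinant
\[ \det\begin{pmatrix}s_1&-1&-u^\dagger\\ 1&s_2&-1\\ u&1&s_3\end{pmatrix}
   =s_1s_2s_3+s_1+s_2uu^\dagger+s_3+u-u^\dagger=h.\qedhere \]
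\end{proof}

\section{From one digit to all digits}\label{sect:cube}

\subsection{A surjectivity theorem}

In this section $Q$ is just a finite index set. Fix $m\ge1$, and put
\[ \Lambda_m=\Lambda/T^m,\qquad \bar\Lambda_m=\Fp[T]/T^m,\qquad
   G=(\varpi\Lambda_m/\varpi^{m+1}\Lambda_m)^-. \]

\begin{theorem}\label{thm:cube}
There are a finite set $Q$ and a non-zero element $h\in R^-$ with the following
property. Let $H\in(\cR/T^m)^-$ be any element whose image in $R$ is a unit
multiple of $h$. Then $x\mapsto H(x)\bmod\varpi^{m+1}$ maps $\{\pm1\}^Q$ onto
$G$.
\end{theorem}

\begin{proof}
For $1\le j\le m$, let $\mathcal E_j$ be an $\Fp$-basis of the
$(-1)^{j+1}$-eigenspace of $\dagger$ on $\bar\Lambda_m$. Multiplication by
$\varpi^j$ identifies this eigenspace with
$(\varpi^j\Lambda_m/\varpi^{j+1}\Lambda_m)^-$. For a large integer $b$, let
\[ Q=\{(j,e,t,i):1\le j\le m,\ e\in\mathcal E_j,\ 1\le t\le j,\ 1\le i\le b\}, \]
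and put
\[ h=\sum_{j=1}^m\ \sum_{e\in\mathcal E_j}e\sum_{i=1}^b\ \prod_{t=1}^jZ_{(j,e,t,i)}
   \ \in R^-. \]

Let $vh$ be the image of $H$ in $R$, with $v$ a unit. Applying $\dagger$ gives
$v^\dagger h=vh$. So we may replace $v$ by the unit $(v+v^\dagger)/2$. The
constant term $v_0\in\bar\Lambda_m$ of $v$, as a polynomial in the $Z_q$, is then
a $\dagger$-invariant unit.

Write $H=\sum_{I\subseteq Q}H_I\prod_{q\in I}Z_q$ with $H_I\in\Lambda_m$. Then
\[ H(x)=\sum_{I\subseteq Q}\varpi^{\#I}H_I\prod_{q\in I}x_q. \]
Every summand lies in $\Lambda_m^-$, and $\varpi$ divides $H_\varnothing$. So
$H(x)$ defines an element of $G$.

Let $\xi$ be a non-trivial complex character of $G$. Let $j$ be the largest
integer such that $\xi$ is non-trivial on the image of $(\varpi^j\Lambda_m)^-$.
Since $v_0\mathcal E_j$ is again a basis of the eigenspace, there is an
$e\in\mathcal E_j$ for which $\eta=\xi(\varpi^jv_0e)$ is a primitive $p$-th root
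of unity.

Consider the $j$ blocks $Q_t=\{(j,e,t,i):1\le i\le b\}$, and fix the coordinates
of $x$ outside them. Write $\EE$ for the average over the remaining coordinates.
Applying the Cauchy--Schwarz inequality once for each block gives
\[ \big|\EE_x\,\xi(H(x))\big|^{2^j}\le
   \EE_{x,x'}\ \xi\Big(\sum_{\epsilon\in\{0,1\}^j}(-1)^{\epsilon_1+\dots+\epsilon_j}
   H(x^\epsilon)\Big). \]
Here $x^\epsilon$ agrees on $Q_t$ with $x$ if $\epsilon_t=0$, and with $x'$ if
$\epsilon_t=1$.

The alternating sum kills the term indexed by $I$ unless $I$ meets every block.
The character $\xi$ kills the terms with $\#I>j$. Only the sets $I$ consisting of
one point from each block remain. For these, the shape of $h$ shows that
$H_I\equiv v_0e\bmod\varpi$ if the $j$ points have the same index $i$, and
$H_I\equiv0\bmod\varpi$ otherwise. The right-hand side therefore factors as
\[ \prod_{i=1}^b\EE_{x,x'}\ \eta^{\prod_t(x_{(j,e,t,i)}-x'_{(j,e,t,i)})}
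   =\Big(1-2^{-j}\big(1-\operatorname{Re}\eta^{2^j}\big)\Big)^b. \]
Indeed, each exponent is non-zero with probability $2^{-j}$, and is then equally
likely to be $2^j$ or $-2^j$. As $p$ is odd, $\eta^{2^j}\ne1$. So the last
expression is at most $\big(1-2^{-m}(1-\cos\frac{2\pi}p)\big)^b$.

This bound is independent of $H$, of $\xi$ and of the fixed coordinates. For
large $b$, the average of $\xi(H(x))$ over $\{\pm1\}^Q$ thus has absolute value
less than $1/\#G$ for every $\xi\ne1$. By Fourier inversion, every element of $G$
is a value of $H$.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thmB}}

Fix $m\ge1$. Take $Q$ and $h$ from Theorem \ref{thm:cube}, and identify $Q$ with
a set of primes as in \S\ref{sect:primes}. Choose $n$ satisfying \eqref{eq:J},
and then choose $P$ by Theorem \ref{thm:prescribe}.

By Propositions \ref{prop:mc} and \ref{prop:leading}, $\Theta$ is congruent
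modulo $J$ to a unit times $\varpi^{d+3}\det Y$. By \eqref{eq:J}, it follows that
\[ \Theta=\varpi^{d+3}H\qquad\text{in }\cR/T^m, \]
where the image of $H$ in $R$ is $vh$ for some unit $v$. The ring $\cR/T^m$ has
no $\varpi$-torsion, so \eqref{eq:theta} gives $H^\dagger=(-1)^{d+3}wH$. If this
sign were $+1$, we would have $(v+v^\dagger)h=0$. That is impossible, since
$v+v^\dagger$ is a unit and $h\ne0$. Hence $H^\dagger=-H$. In particular we
recover the known parity relation $w=(-1)^d$.

Now let $F\in\varpi^{d+4}\Lambda$ satisfy $F^\dagger=wF$. Then
$\varpi^{-d-3}F\in(\varpi\Lambda)^-$. By Theorem \ref{thm:cube} there is an $x$
with $H(x)\equiv\varpi^{-d-3}F\bmod(\varpi^{m+1},T^m)$. Thus
\[ \cL_{\chi_x}=\Theta(x)\equiv F\pmod{(\varpi^{m+1},T^m)}. \]
As $m$ was arbitrary, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thmA}}

The function $F=c\cdot L_p(E,\chi,s)$ satisfies $F^\dagger=\varepsilon F$ with
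$\varepsilon=w\bar c/c\in\cO^\times$. Since $\cO^\times$ is compact, every limit
of such functions satisfies an equation of the same kind.

Conversely, suppose that $F^\dagger=\varepsilon F$. The closure contains $0$, so
we may assume $F\ne0$, and then $\varepsilon\bar\varepsilon=1$. By Hilbert's
Theorem 90 we may rescale $F$ so that $F^\dagger=wF$.

The substitution $T=(1+p)^{s-1}-1$ defines a continuous map $\Lambda\to\cA_\rho$
which commutes with $\dagger$. The image of $K[T]$ is dense, because
$s-1=\log_p(1+T)/\log_p(1+p)$ on our disc. If $F_0\in K[T]$ is close to $F$, then
so is $F_1=\frac12(F_0+wF_0^\dagger)$. For large $k$, the element $p^kF_1$ lies
in $\varpi^{d+4}\Lambda$ and satisfies the hypothesis of Theorem \ref{thmB}. So
$F_1$ is a limit of functions $p^{-k}L_p(E,\chi,s)$.\qed

\subsection{Proof of Corollary \ref{corC}}

Let $W\in\Zp[T]$ be non-zero. Since $w=(-1)^d$, Theorem \ref{thmB} applies to
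$F=\varpi^{d+4}WW^\dagger$. Convergence in $\Lambda$ implies uniform convergence
on each closed disc $\Delta$ of radius less than $1$ in the open unit disc. Once
the supremum norms on $\Delta$ satisfy $\|\cL_\chi-F\|<\|F\|$, the series
$\cL_\chi$ and $F$ have the same number of zeros in $\Delta$.

For (i), take $W$ to vanish at a given point of $\overline{\QQ}_p$ in the open
unit disc, and let $\Delta$ be a small disc about that point.

For (ii), take $W=(T-p^a)^k$ with $a$ large. Then $F(0)\ne0$, so
$\cL_\chi(0)\ne0$ whenever $\cL_\chi$ is close enough to $F$. By
\eqref{eq:interp} and complex conjugation, $L(E,\chi,1)\ne0$.

For (iii), apply Theorem \ref{thmB} to the constant $F=(1-\alpha^{-1})^2a$, and
use \eqref{eq:interp}.\qed

\begin{thebibliography}{FIMR}

\bibitem[AIM]{AIM} American Institute of Mathematics, \emph{Zeros of $p$-adic
$L$-functions}, in the problem list \emph{$L$-functions and random matrix
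theory}, \url{https://aimath.org/WWN/lrmt/articles/html/153a/}.

\bibitem[AGL]{AGL} J.~Andrade, S.~Gonek and Y.~Lee, \emph{Universality of
$L$-functions over function fields}, arXiv:1809.00483.

\bibitem[Ba]{Ba} B.~Bagchi, \emph{The statistical behaviour and universality
properties of the Riemann zeta-function and other allied Dirichlet series},
Ph.D. thesis, Indian Statistical Institute, 1981.

\bibitem[BCS]{BCS} A.~Burungale, F.~Castella and C.~Skinner, \emph{Base change
and Iwasawa main conjectures for $\GL_2$}, Int. Math. Res. Not. (2025).

\bibitem[DK]{DK} D.~Delbourgo and H.~Knospe, \emph{On Iwasawa
$\lambda$-invariants for abelian number fields and random matrix heuristics},
arXiv:2207.06287.

\bibitem[EJV]{EJV} J.~Ellenberg, S.~Jain and A.~Venkatesh, \emph{Modeling
$\lambda$-invariants by $p$-adic random matrices}, Comm. Pure Appl. Math.
\textbf{64} (2011).

\bibitem[FKK]{FKK} J.~Fearnley, H.~Kisilevsky and M.~Kuwata, \emph{Vanishing and
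non-vanishing Dirichlet twists of $L$-functions of elliptic curves}, J. Lond.
Math. Soc. \textbf{86} (2012).

\bibitem[FIMR]{FIMR} J.~Friedlander, H.~Iwaniec, B.~Mazur and K.~Rubin,
\emph{The spin of prime ideals}, Invent. Math. \textbf{193} (2013).

\bibitem[FK]{FK} T.~Fukaya and K.~Kato, \emph{A formulation of conjectures on
$p$-adic zeta functions in noncommutative Iwasawa theory}, Amer. Math. Soc.
Transl. Ser. 2 \textbf{219} (2006).

\bibitem[Gr]{Gr} R.~Greenberg, \emph{Iwasawa theory for elliptic curves}, in
Lecture Notes in Math. \textbf{1716}, Springer, 1999.

\bibitem[GV]{GV} R.~Greenberg and V.~Vatsal, \emph{On the Iwasawa invariants of
elliptic curves}, Invent. Math. \textbf{142} (2000).

\bibitem[Ka]{Ka} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta
functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[KLR]{KLR} C.~Khare, M.~Larsen and R.~Ramakrishna, \emph{Constructing
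semisimple $p$-adic Galois representations with prescribed properties}, Amer. J.
Math. \textbf{127} (2005).

\bibitem[KSV]{KSV} H.~Knospe, J.~Shen and R.~Van Peski, \emph{Refined random
matrix conjectures for zeros of $p$-adic $L$-functions}, arXiv:2611.17706.

\bibitem[KN]{KN} D.~Kriz and A.~C.~Nordentoft, \emph{Horizontal $p$-adic
$L$-functions}, arXiv:2310.20678.

\bibitem[Ku]{Ku} M.~Kurihara, \emph{The structure of Selmer groups of elliptic
curves and modular symbols}, in Iwasawa Theory 2012, Springer, 2014.

\bibitem[MR1]{MR1} B.~Mazur and K.~Rubin, \emph{Kolyvagin systems}, Mem. Amer.
Math. Soc. \textbf{168} (2004).

\bibitem[MR2]{MR2} B.~Mazur and K.~Rubin, \emph{Organizing the arithmetic of
elliptic curves}, Adv. Math. \textbf{198} (2005).

\bibitem[MTT]{MTT} B.~Mazur, J.~Tate and J.~Teitelbaum, \emph{On $p$-adic
analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math.
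\textbf{84} (1986).

\bibitem[Ne]{Ne} J.~Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque
\textbf{310} (2006).

\bibitem[Se1]{Se1} J.-P.~Serre, \emph{Abelian $l$-adic representations and
elliptic curves}, Benjamin, 1968.

\bibitem[Se2]{Se2} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points
d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972).

\bibitem[Se3]{Se3} J.-P.~Serre, \emph{Quelques applications du th\'eor\`eme de
densit\'e de Chebotarev}, Publ. Math. IH\'ES \textbf{54} (1981).

\bibitem[SU]{SU} C.~Skinner and E.~Urban, \emph{The Iwasawa main conjectures for
$\GL_2$}, Invent. Math. \textbf{195} (2014).

\bibitem[Sm]{Sm} A.~Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class
groups, and Goldfeld's conjecture}, arXiv:1702.02325.

\bibitem[Vo]{Vo} S.~M.~Voronin, \emph{Theorem on the ``universality'' of the
Riemann zeta-function}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{39} (1975).

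\end{thebibliography}

\end{document}
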